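\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\St}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Optimality of Kittel's stripe domains in ferromagnetic plates of finite thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ferromagnetic plates with strong perpendicular anisotropy whose thickness is comparable to the domain width, so that no two-dimensional reduction is available. We prove that Kittel's straight, equally spaced stripes with vertical walls minimize the sharp interface energy among all three-dimensional domain patterns, for every thickness up to $30$ characteristic lengths. This is about one full period of the pattern. No other pattern attains the same energy, and patterns of nearly minimal energy are close to stripes in most of the sample, whatever its size. The ground state energy density of the full micromagnetic model with quality factor $Q$ agrees with Kittel's value up to a factor $1\pm Q^{-1/2}$. A bound on the thickness is necessary: we show that beyond $1000$ characteristic lengths the stripes are unstable.
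\end{abstract}

\tableofcontents

\section{Introduction}

A ferromagnetic plate whose easy axis is normal to its faces lowers its stray field energy by splitting into domains. Following Landau and Lifshitz \cite{LL}, Kittel \cite{Ki} proposed in 1946 that for strong anisotropy these domains are parallel slabs of equal width, magnetized alternately up and down. M\'alek and Kambersk\'y \cite{MK} and Kooy and Enz \cite{KE} computed the energy of this structure for arbitrary thickness. Their formula is the standard tool for inferring the wall energy from an observed period \cite{HS}. It rests, however, on an ansatz. Domains may also form bubbles or mazes, walls may tilt or undulate near the surfaces \cite{Go}, and spikes of reversed magnetization may enter the plate. The question is whether the stripes beat all of these competitors.

The mathematical literature has concentrated on the two ends of the thickness scale. For very thick plates, Choksi, Kohn and Otto \cite{CK,CKO} found the scaling of the minimal energy, which is achieved by branched domains and not by stripes; see also \cite{OV,RR}. For films thinner than a domain wall, Kn\"upfer, Muratov and Nolte \cite{KMN} reduced the energy to two dimensions, located the onset of domain formation and determined the minimal energy up to a constant factor; see also \cite{BK}. Between these ends lies the regime in which the thickness is comparable to the characteristic length $l_c$ of the material, and hence to the domain width. It contains the classical magnetic bubble films \cite{MS}. To our knowledge, no ground state has been identified in this regime.

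In this paper we show that Kittel's stripes are the ground states of the three-dimensional sharp interface energy for every thickness up to $30\,l_c$. We make no assumption on the geometry or topology of the competitors. The range includes the exponential law for the domain width in thin films \cite{KG} and the minimum of the width near $4\,l_c$. At its upper end, Kittel's square root law is accurate to one percent. We also transfer the result to the full micromagnetic energy, with an explicit error that does not depend on the size of the sample.

Optimality of stripes is known for several related models. For spin systems and perimeter functionals with rapidly decaying repulsion, close to the onset of pattern formation, see \cite{GS,GR,DR1,DR2}. Giuliani and M\"uller \cite{GM} used reflection positivity to show that unbranched periodic twins are optimal, in a suitable regime, in a model of martensite with one horizontal dimension. The closest work is that of Reggiani \cite{Re1,Re2}, who proved that lamellae minimize the isotropic Ohta--Kawasaki and Yukawa energies. We follow the strategy of \cite{Re1}, which combines a band-limited minorant of the interaction, as in \cite{CE}, with the translation estimate for $BV$ functions.

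If the magnetization is required to be constant across a plate of thickness $T$, the stray field energy has the Fourier multiplier
\[
\frac{1-e^{-|k|T}}{|k|}=\frac2\pi\int_0^\infty\frac{1-\cos\lambda T}{|k|^2+\lambda^2}\dd\lambda .
\]
Within that class, optimality of stripes follows from \cite{Re1} by superposition, for every $T$. In the unrestricted problem it is false for large $T$. The difficulty is that the horizontal slices of the plate prefer different periods, and one has to show that their coupling outweighs this preference. Our main tool for this is an operator inequality in the thickness variable, which is sharp at every harmonic of the stripe pattern.

We do not determine the thickness at which stripes first cease to be optimal. Our results place it between $30\,l_c$ and $1000\,l_c$.

\paragraph{Notation:} We write $x=(x',x_3)$, $m=(m',m_3)$ and $\T^2_\ell=\R^2/\ell\Z^2$. Functions on $\T^2_\ell$ are regarded as periodic functions on $\R^2$. The mean of a function or measure $v$ over $\T_\ell^2$ is $\av v$, and $\hat v_k=\av{e^{-ik\cdot x'}v}$ for $k\in\frac{2\pi}{\ell}\Z^2$. For $u=u(x',x_3)$ we set $u_z=u(\cdot,z)$. For a function $\psi$ on $(0,L)$ we put
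\[
\ol\psi=\frac1L\int_0^L\psi\dd z,\qquad \Var\psi=\ol{|\psi-\ol\psi|^2},\qquad \wt\psi(z)=\frac{\psi(z)+\psi(L-z)}2 .
\]
The uniform probability measure on $\Sp^2$ is denoted by $\mathrm d\omega$. Sums over $n$ run over the positive odd integers.

\section{Setting}

Let $l_{\rm ex}$ be the exchange length and $Q>1$ the quality factor, normalized as in \cite{KMN}. We measure lengths in units of $l_c=2\sqrt Q\,l_{\rm ex}$. The plate has thickness $T$, the magnetization has period $\ell$ in both horizontal directions, and there is no applied field. With $\Omega=\T^2_\ell\times(0,T)$, the micromagnetic energy per unit area of $m\in H^1(\Omega;\Sp^2)$ is
\begin{equation}
E[m]=\frac1{\ell^2}\int_\Omega\Big(\frac1{4Q}|\nabla m|^2+Q|m'|^2\Big)\dd x+\frac1{\ell^2}\int_{\T^2_\ell\times\R}|h[m]|^2\dd x .
\end{equation}
Here $m$ is extended by zero, and $h=h[m]\in L^2$ solves $\nabla\times h=0$ and $\nabla\cdot(h+m)=0$. The map $m\mapsto-h[m]$ is an orthogonal projection in $L^2$. In these units a wall has width of order $1/Q$. The films in \cite{KMN} satisfy $T\ll1/Q$, whereas we keep $T$ fixed as $Q\to\infty$.

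\subsection{The reduced energy $F$ and Kittel's stripes}

For large $Q$ one expects $m\approx ue_3$ with $u=\pm1$. For $u\in BV(\Omega;[-1,1])$ we define
\begin{equation}
F[u]=\frac1{\ell^2}\Big(\int_\Omega|\nabla u|+\int_{\T^2_\ell\times\R}|h[ue_3]|^2\dd x+\int_\Omega(1-u^2)\dd x\Big).
\end{equation}
When $|u|=1$, this is the sharp interface energy of domain theory. The last term allows us to apply our results directly to $u=m_3$.

Let $\St_d$ be the family of stripe patterns of width $d$, that is, of the functions
\[
u(x)=\sgn\cos\big(\tfrac\pi d\,\nu\cdot x'+\varphi\big),\qquad\nu\in\Sp^1,\ \varphi\in\R .
\]
We call $d$ \emph{compatible} with $\ell$ if one of them is $\ell$-periodic. This means that $\ell=2d|j|$ for some $j\in\Z^2$. By \eqref{eq:S} below, the energy of such a pattern is
\begin{equation}
f(T,d)=\frac{2T}d+\frac{8d}{\pi^3}\sum_n\frac{1-e^{-n\pi T/d}}{n^3}.
\end{equation}
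To minimize in $d$, we put $L=\pi T/d$ and introduce
\begin{equation}\label{eq:a}
a(z)=z\log\coth\frac z2=2z\sum_n\frac{e^{-nz}}n,\qquad
\int_0^La\dd z=2\sum_n\frac{1-(1+nL)e^{-nL}}{n^3}.
\end{equation}
Then $\partial_df=\frac{2T}{d^2}\big(\frac{2T\ol a}{\pi L}-1\big)$. The quotient $\ol a/L=\int_0^1s\log\coth(sL/2)\dd s$ decreases strictly from $\infty$ to $0$ as $L$ grows. Hence $f(T,\cdot)$ has a unique minimizer $d_*$, characterized by
\begin{equation}\label{eq:opt}
\frac\pi{d_*}=\frac LT=\frac2\pi\,\ol a .
\end{equation}
We write $f_*(T)=f(T,d_*)$. The solution $L$ of \eqref{eq:opt} increases with $T$. Since $\int_0^{6.3}a=2.0767\ldots$, the value $L=6.3$ corresponds to $T=30.01\ldots$, and so
\begin{equation}\label{eq:range}
T\le30\quad\Longrightarrow\quad L\le6.3 .
\end{equation}

\section{Main results and overview of the proof}

In a large sample the direction of the stripes can vary slowly at little cost. We therefore measure the distance to stripes in windows of a fixed radius $R$:
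\[
D_R[u]=\frac1{\ell^2}\int_{\T^2_\ell}\ \min_{v\in\St_{d_*}}\int_{B_R(y)\times(0,T)}|u-v|\dd x\dd y .
\]

\subsection{Results for the full energy $E$}

\begin{theorem}[Ground state energy and domain pattern]\label{th:E}
Let $0<T\le30$.
\begin{enumerate}
\item[(i)] For all $Q>1$, all $\ell>0$ and every $d$ compatible with $\ell$,
\[
(1-Q^{-1/2})\,f_*(T)\le\inf E\le(1+Q^{-1/2})\,f(T,d).
\]
In particular, $\inf E\to f_*(T)$ as $Q\to\infty$ and $\ell\to\infty$, at any relative rate.
\item[(ii)] Let $Q_j\to\infty$, let $\ell_j>0$ be arbitrary, and suppose that the corresponding energies satisfy $E[m^j]\to f_*(T)$. Then $D_R[m^j_3]\to0$ for every $R>0$.
\end{enumerate}
\end{theorem}

\subsection{Results for the reduced energy $F$}

\begin{theorem}[Optimality of stripes]\label{th:F}
Let $0<T\le30$.
\begin{enumerate}
\item[(i)] For all $\ell>0$ and all $u\in BV(\Omega;[-1,1])$,
\[
F[u]\ge f_*(T),
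\]
with equality if and only if $u\in\St_{d_*}$.
\item[(ii)] If $\ell_j>0$ are arbitrary and $F[u^j]\to f_*(T)$, then $D_R[u^j]\to0$ for every $R>0$.
\end{enumerate}
\end{theorem}

Thus, if $d_*$ is compatible with $\ell$, the minimizers of $F$ are exactly the periodic members of $\St_{d_*}$. For general $\ell$, the widths $d=\ell/(2N)$ with $N\in\mathbb N$ show that $\inf F\to f_*(T)$ as $\ell\to\infty$. Part (ii) therefore describes the ground states of all large samples.

\begin{theorem}[Instability in thick plates]\label{th:thick}
Let $T\ge1000$ and let $\ell$ be an integer multiple of $8d_*$. Then there are $u^\eps\in BV(\Omega;\{\pm1\})$ which converge in $L^1$ to a member of $\St_{d_*}$ as $\eps\to0$ and satisfy $F[u^\eps]<f_*(T)$.
\end{theorem}

The proof of Theorem \ref{th:F} splits the stray field energy into an integral of energies of horizontal slices and a nonnegative coupling term. The energy of each slice can be bounded from below in terms of its perimeter, with equality for stripes. The coefficient of the perimeter in this bound depends on the height of the slice, however, while the wall energy supplies the same coefficient at every height. We add a correction which makes the coefficient constant and vanishes at all harmonics of the stripes. The corrected bound need not hold for individual slices. We show that it holds for the whole plate once the coupling term is included.

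\section{A bound on the stray field energy}\label{sec:bound}

In this section the plate is $\T^2_\ell\times(0,L)$ and the reference stripes have width $\pi$. The stray field energy has the Fourier multiplier $k_3^2/(|k'|^2+k_3^2)$. Hence
\begin{equation}\label{eq:S}
S[u]:=\frac1{\ell^2}\int|h[ue_3]|^2\dd x=\sum_kK_{|k|}(\hat u_k),
\end{equation}
where $\hat u_k$ is a function of $z\in(0,L)$ and
\[
K_\kappa(\psi)=\int|\psi|^2\dd z-\frac\kappa2\iint e^{-\kappa|z-z'|}\psi(z)\psi(z')^*\dd z\dd z' .
\]
The form $K_\kappa$ is nonnegative and nonincreasing in $\kappa$. Expanding the square gives
\begin{equation}\label{eq:split}
K_\kappa(\psi)=\int_0^LP_\kappa|\psi|^2\dd z+N_\kappa(\psi),
\end{equation}
with
\[
P_\kappa(z)=\frac{e^{-\kappa z}+e^{-\kappa(L-z)}}2,\qquad
N_\kappa(\psi)=\frac\kappa4\int_0^L\!\!\int_0^Le^{-\kappa|z-z'|}|\psi(z)-\psi(z')|^2\dd z\dd z' .
\]

\subsection{Horizontal slices}

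The next two lemmas are variants of the translation estimate and its equality case in \cite{Re1}. For $v:\R^2\to[-1,1]$, $\xi\in\R^2$ and $s\in[0,1]$, let
\[
\Gamma_{\xi,s}v=|v(\cdot+s\xi)-v|+|v(\cdot+\xi)-v(\cdot+s\xi)|-|v(\cdot+\xi)-v|\ \ge0,
\]
and set $\Gamma_tv=\int_0^1\int_{\Sp^2}\Gamma_{t\omega',s}v\dd\omega\dd s$.

\begin{lem}\label{le:wave}
For $v\in BV(\T^2_\ell;[-1,1])$ and $t>0$,
\[
W(v,t):=\sum_k\cos(t|k|)|\hat v_k|^2-\av{v^2}+t\av{|\nabla v|}\ \ge\ \av{\Gamma_tv}\ \ge\ 0 .
\]
If $v\in\St_\pi$ and $t\le\pi$, then $W(v,t)=0$.
\end{lem}

\begin{proof}
Let
\[
C(t)=\int_{\Sp^2}\av{v\,v(\cdot+t\omega')}\dd\omega=\sum_k\frac{\sin t|k|}{t|k|}|\hat v_k|^2 .
\]
The sum in the definition of $W$ equals $(tC)'$, so
\[
W=\Big(C(t)-C(0)+\frac t2\av{|\nabla v|}\Big)+t\Big(C'(t)+\frac12\av{|\nabla v|}\Big).
\]
We have $\av{|v(\cdot+\xi)-v|}\le\av{|\xi\cdot\nabla v|}$ and $\int\av{|\omega'\cdot\nabla v|}\dd\omega=\frac12\av{|\nabla v|}$. Since $|v|\le1$, this gives $|C'|\le\frac12\av{|\nabla v|}$, and the second bracket is nonnegative. The first bracket equals
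\[
\int_{\Sp^2}\Big(\av{|t\omega'\cdot\nabla v|}-\tfrac12\av{|v(\cdot+t\omega')-v|^2}\Big)\dd\omega .
\]
This is at least $\av{\Gamma_tv}$, by the same translation estimate and because $r^2/2\le r$ on $[0,2]$. The last claim is the identity $\frac8{\pi^2}\sum_nn^{-2}\cos nt=1-\frac{2t}\pi$ on $[0,\pi]$.
\end{proof}

Let $\mathcal Mv=\int_{\Sp^2}v(\cdot+\pi\omega')\dd\omega$. This operator has the multiplier $\sin(\pi|k|)/(\pi|k|)$.

\begin{lem}\label{le:rigid}
Let $v:\R^2\to\{\pm1\}$ be measurable, with $\mathcal Mv=0$ and $\Gamma_tv=0$ for almost every $t\in(0,\pi)$. Then $v\in\St_\pi$.
\end{lem}

\begin{proof}
Translations are continuous in $L^1_{\rm loc}$, so $\Gamma_{\xi,s}v=0$ almost everywhere for all $|\xi|\le\pi$ and all $s$. Let $U_\pm$ be the set of points where $\{v=\pm1\}$ has density one. If two points of $U_+$ are at distance at most $\pi$, it follows that the segment between them lies in $U_+$. The same holds for $U_-$.

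In every open disc of diameter $\pi$, the sets $U_\pm$ are therefore convex, disjoint, and cover almost every point. So $v$ is either constant in the disc or jumps across a single chord. Consequently the jump set consists of disjoint complete lines, which are parallel and at least $\pi$ apart. After a rotation $v=v(x_1)$, and $\mathcal Mv=\frac1{2\pi}\int_{-\pi}^\pi v(x_1+s)\dd s$. Since this vanishes, $v$ cannot be constant on an interval longer than $\pi$.
\end{proof}

\subsection{The comparison kernel}

The following proposition is the central step of the paper.

\begin{proposition}\label{pr:key}
Let $0<L\le6.3$ and $\sigma=\frac2\pi\ol a$. There is a continuous function $g>0$ on $(0,L)\times(0,\pi)$ such that $G_\kappa(z)=\int_0^\pi g(z,t)\cos\kappa t\dd t$ has the following properties.
\begin{enumerate}
\item[(i)] For every $z$ we have $\int_0^\pi t\,g(z,t)\dd t=\sigma$ and $G_0(z)<1$.
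\item[(ii)] If $\kappa$ is an odd integer, then $G_\kappa=P_\kappa$. There is $c_L>0$ such that
\[
\int_0^L(P_\kappa-G_\kappa)\dd z\ge c_L\frac{\cos^2(\pi\kappa/2)}{1+\kappa^2}\qquad\text{for all }\kappa\ge0 .
\]
\item[(iii)] For all $\kappa\ge0$ and $\psi\in L^2((0,L);\mathbb C)$ we have $K_\kappa(\psi)\ge\int_0^LG_\kappa|\psi|^2\dd z$.
\end{enumerate}
\end{proposition}

Besides $a$, the construction uses the functions
\[
\beta(z)=\frac z{\sinh z},\qquad b(z)=-\beta'(z)=\frac{z\cosh z-\sinh z}{\sinh^2z},\qquad\Lambda=\ol a-\wt a .
\]
Note that $a''=b-1/\sinh z$ and $\ol\Lambda=0$. Let $\rho_\kappa$ be the bounded solution of $-\rho''+\kappa^2\rho=b$ on $(0,\infty)$ with $\rho(0)=0$. Explicitly,
\begin{equation}\label{eq:rho}
\rho_\kappa(z)=\int_0^\infty\frac{\sinh(\kappa\min\{z,z'\})}\kappa\,e^{-\kappa\max\{z,z'\}}\,b(z')\dd z',\qquad\rho_0(z)=\int_0^z\beta .
\end{equation}
The elementary estimates we need are collected in the next lemma, which is proved in the appendix.

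\begin{lem}\label{le:elem}
We have $0<b\le\frac13\min\{z,1\}$ and $-b''\le\frac75b$ on $(0,\infty)$. For $0<L\le6.3$,
\begin{equation}\label{eq:Lam}
-\wt b\le\Lambda\le\min\Big\{\frac{\rho_0(L)}4,\ 2.104\,\ol b\Big\},\qquad
\ol{\Lambda^2}\le\min\Big\{\frac{L^2}{114},\ \frac{0.086}L\Big\}.
\end{equation}
\end{lem}

We record two lower bounds for $\rho_\kappa$ on $(0,L)$:
\begin{equation}\label{eq:rholow}
\wt\rho_\kappa\ge\frac{\wt b}{\kappa^2+1.4},\qquad
\wt\rho_\kappa\ge\frac{\rho_0(L)}2\exp\Big(-\frac{\pi^2\kappa L}{4\rho_0(L)}\Big).
\end{equation}
The first follows from $-b''\le\frac75b$ and the maximum principle. For the second, use $\sinh r\ge r$ in \eqref{eq:rho} and apply Jensen's inequality to the measure $\min\{z,z'\}b(z')\dd z'$, which has mass $\rho_0(z)$. Since $\int_0^\infty z'b(z')\dd z'=\pi^2/4$, this gives
\[
\rho_\kappa(z)\ge\rho_0(z)\exp\Big(-\frac{\pi^2\kappa z}{4\rho_0(z)}\Big).
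\]
The function $\rho_0$ is concave and vanishes at $0$. Hence $z/\rho_0(z)$ increases and $\rho_0$ is subadditive, which yields the claim.

For $z>0$ and $0\le t\le\pi$, put $\theta=\pi-t$ and define
\[
g^0(z,t)=\frac2{\pi^2}\operatorname{Im}\frac{\theta+iz}{\sin(\theta+iz)}
=\frac2{\pi^2}\,\frac{z\cosh z\sin\theta-\theta\sinh z\cos\theta}{\sinh^2z+\sin^2\theta}.
\]
The cosine transform of $g^0(z,\cdot)$ is the extremal minorant of $e^{-z|\kappa|}$ found by Graham and Vaaler \cite{GV}. We derive the properties we need directly.

\begin{lem}\label{le:g0}
For $z>0$ and $\kappa\ge0$,
\[
\int_0^\pi t\,g^0\dd t=\frac2\pi a(z),\qquad
\int_0^\pi g^0\cos\kappa t\dd t=e^{-\kappa z}-\frac4{\pi^2}\cos^2\Big(\frac{\pi\kappa}2\Big)\rho_\kappa(z).
\]
Moreover, $g^0(z,t)>\frac2{\pi^2}b(z)\sin t$ for $0<t<\pi$.
\end{lem}

\begin{proof}
The function $g^0$ is harmonic and satisfies
\[
g^0(z,\pi)=0,\qquad g^0(z,0)=\frac2{\pi\sinh z},\qquad
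\partial_tg^0(z,0)=-\partial_tg^0(z,\pi)=\frac2{\pi^2}b(z).
\]
For smooth $\phi$, let $J(z)=\int_0^\pi g^0\phi\dd t$. Two integrations by parts give
\[
J''=\frac2{\pi^2}\big(\phi(0)+\phi(\pi)\big)b-\frac{2\phi'(0)}{\pi\sinh z}-\int_0^\pi g^0\phi''\dd t .
\]
Clearly $J(\infty)=0$. The function $\zeta/\sin\zeta-\pi/(\pi-\zeta)$ is holomorphic near $[0,\pi]$ and real on this interval. Hence $g^0-\frac2\pi\frac z{z^2+t^2}\to0$ uniformly as $z\to0$, and $J(0+)=\phi(0)$. For $\phi=t$ we obtain $J''=\frac2\pi a''$, and so $J=\frac2\pi a$. For $\phi=\cos\kappa t$ we obtain $J''-\kappa^2J=\frac4{\pi^2}\cos^2(\pi\kappa/2)\,b$, which gives the second identity.

The final inequality is equivalent to
\[
(1-\theta\cot\theta)\sinh^3z>(z\cosh z-\sinh z)\sin^2\theta .
\]
It holds because $1-\theta\cot\theta>\theta^2/3$ and $b\le z/3\le\frac13\sinh z$.
\end{proof}

We now define
\begin{equation}\label{eq:g}
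g(z,t)=\frac{g^0(z,t)+g^0(L-z,t)}2+\frac2{\pi^2}\Lambda(z)\sin t .
\end{equation}
By Lemma \ref{le:g0} and $\Lambda\ge-\wt b$, this function is positive. Its first moment in $t$ is $\frac2\pi(\wt a+\Lambda)=\sigma$. Set
\[
\chi=\chi(\kappa)=\frac{4\cos^2(\pi\kappa/2)}{\pi^2(\kappa^2-1)^2}=\frac4{\pi^2}\prod_{n=3,5,\dots}\Big(1-\frac{\kappa^2}{n^2}\Big)^2 .
\]
Since $\int_0^\pi\sin t\cos\kappa t\dd t=2\cos^2(\pi\kappa/2)/(1-\kappa^2)$, we find
\begin{equation}\label{eq:V}
V_\kappa:=P_\kappa-G_\kappa=\chi\,(\kappa^2-1)^2\,\wt\rho_\kappa+\chi\,(\kappa^2-1)\,\Lambda .
\end{equation}
Together with $\ol\Lambda=0$ and \eqref{eq:rholow}, this proves part (ii) of Proposition \ref{pr:key}. By \eqref{eq:split}, it remains to show that $V_0>0$ and that
\begin{equation}\label{eq:goal}
N_\kappa(\psi)+\int_0^LV_\kappa|\psi|^2\dd z\ge0 .
\end{equation}

\subsection{Coupling across the thickness}

Replace $\psi$ by $\big(\frac12|\psi(z)|^2+\frac12|\psi(L-z)|^2\big)^{1/2}$. This leaves the integral in \eqref{eq:goal} unchanged and, by the triangle inequality, does not increase $N_\kappa$. We may thus assume that $\psi$ is real and symmetric about $L/2$.

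\begin{lem}\label{le:gap}
For such $\psi$ and $y=\kappa L$,
\[
\frac1LN_\kappa(\psi)\ge\mu\Var\psi,\qquad\mu=\frac{1-e^{-y}}{2\,(1+y^2/4\pi^2)} .
\]
\end{lem}

\begin{proof}
Let $\kappa>0$ and $H=L/2$. By symmetry, $N_\kappa(\psi)$ is the integral of $|\psi(z)-\psi(z')|^2$ over $(0,H)^2$ against a symmetric kernel. For $z<z'$ this kernel is
\[
\kappa e^{-\kappa(H-z)}\cosh\kappa(H-z')\ \ge\ \frac{1-e^{-y}}2\cdot\frac{\kappa\cosh\kappa z\,\cosh\kappa(H-z')}{\sinh\kappa H}.
\]
The last fraction is the kernel of $\kappa^2(\kappa^2-\partial_z^2)^{-1}$ on $(0,H)$ with Neumann conditions. This operator fixes the constants, and its next eigenvalue is $\kappa^2/(\kappa^2+\pi^2/H^2)$. The integral against its kernel is therefore at least $2(1+y^2/4\pi^2)^{-1}\int_0^H|\psi-\ol\psi|^2$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{pr:key}]
We may assume that $\kappa$ is not an odd integer. Let $B=\chi(\kappa^2-1)\Lambda$. By \eqref{eq:V}, either bound in \eqref{eq:rholow} gives $V_\kappa\ge A+B$ with a positive function $A$. Put $\psi_0=\ol{A\psi}/\ol A$ and $\psi_1=\psi-\psi_0$. Since $\ol{A\psi_1}=\ol B=0$,
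\[
\ol{(A+B)\psi^2}=\ol A\,\psi_0^2+2\psi_0\,\ol{B(\psi-\ol\psi)}+\ol{(A+B)\psi_1^2}.
\]
We complete the square in $\psi_0$ and use Lemma \ref{le:gap}. Then \eqref{eq:goal} follows from
\begin{equation}\label{eq:crit}
\frac{\ol{B^2}}{\ol A}\Var\psi+\ol{(A+B)_-\,\psi_1^2}\le\mu\Var\psi,
\end{equation}
where $(\cdot)_-\ge0$ denotes the negative part.

Let $M=\min\{L,2\}$ and $\alpha=\ol{\Lambda^2}/\ol b$. We have $\ol b=(1-\beta(L))/L\ge L/(6+L^2)$, so Lemma \ref{le:elem} gives
\begin{equation}\label{eq:num}
\wt b\le\frac M6,\qquad\alpha\le\min\Big\{\frac M{10},\ 0.086\Big(1+\frac6{L^2}\Big)\Big\},\qquad\ol{\Lambda^2}\le0.0101\,M^2 .
\end{equation}
For $L\ge2$, the worst case for the last two bounds involving $M$ is $L^3=114\cdot0.086$, where the two estimates for $\ol{\Lambda^2}$ in \eqref{eq:Lam} agree.

\medskip\noindent\emph{Case 1: $\kappa>1$.}
Put $Z=\chi\,(\kappa^2+1.4)$ and $\vartheta=(\kappa^2-1)/(\kappa^2+1.4)\in(0,1)$. The first bound in \eqref{eq:rholow} gives $A=Z\vartheta^2\wt b$, and $B=Z\vartheta\Lambda$. Hence $\ol{B^2}/\ol A=Z\alpha$ and
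\[
A+B\ge-Z\vartheta(1-\vartheta)\wt b\ge-\tfrac14Z\,\wt b .
\]
Since $\psi_0$ is the mean of $\psi$ with weight $\wt b$, we have $\ol{\wt b\psi_1^2}\le\ol{\wt b(\psi-\ol\psi)^2}\le\frac M6\Var\psi$. It thus suffices to show that $Z(\alpha+M/24)\le\mu$.

Let $\kappa_0=1+2/\pi$. We use $\chi\le(1+\kappa)^{-2}$ for $\kappa\le\kappa_0$ and $\chi\le\frac4{\pi^2}(\kappa^2-1)^{-2}$ for $\kappa\ge\kappa_0$. This gives $Z\le0.6$ and $\kappa^2Z\le0.6\kappa_0^2\le1.61$. So it is enough that
\[
(0.6+0.041L^2)\Big(\alpha+\frac M{24}\Big)\le\frac{1-e^{-L}}2 .
\]
For $L\le2$, the left side is at most $0.11L$ and the right side is at least $0.21L$. For $2\le L\le6.3$, the right side exceeds $0.43$ and the left side is at most $(0.6+0.041L^2)(0.17+0.516/L^2)$. The latter expression is convex in $L^2$ and is below $0.41$ at both endpoints.

\medskip\noindent\emph{Case 2: $\kappa<1$ and $y\ge0.805M$.}
We take the same $A$. Now \eqref{eq:Lam} gives $(A+B)_-\le2.104\,\chi(1-\kappa^2)\ol b$. By the Cauchy--Schwarz inequality, $(\ol\psi-\psi_0)^2\le\Var\psi\,\Var\wt b/(\ol b)^2$, and therefore
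\[
\ol{\psi_1^2}\le\frac{\ol{(\wt b)^2}}{(\ol b)^2}\Var\psi\le\frac M{6\ol b}\Var\psi .
\]
With $\alpha\le M/10$, the left side of \eqref{eq:crit} is at most $\chi M(0.491-0.251\kappa^2)\Var\psi$. The product formula for $\chi$ gives $\chi\le\frac4{\pi^2}(1+0.467\kappa^2)^{-1}$. Also $y^2/4\pi^2\le1.006\kappa^2$ and
\[
(0.491-0.251\kappa^2)(1+1.006\kappa^2)\le0.492\,(1+0.467\kappa^2).
\]
Since $0.492\cdot4/\pi^2<1/5$, it suffices that $1-e^{-y}\ge2M/5$. By concavity, $1-e^{-0.805M}\ge\frac M2(1-e^{-1.61})\ge2M/5$.

\medskip\noindent\emph{Case 3: $\kappa<1$ and $y<0.805M$.}
Put $r=\rho_0(L)$, $s=\pi^2y/(4r)$ and $w=1-\kappa^2$. We have
\[
\rho_0(2)=\frac{\pi^2}4-2\sum_n\frac{(1+2n)e^{-2n}}{n^2}>1.65,
\]
so $0.825M\le r\le L$. Hence $s\le2.41$ and $\kappa\le4s/\pi^2$. The second bound in \eqref{eq:rholow} gives the constant $A=\frac12\chi w^2re^{-s}$, and $\Lambda\le r/4$ yields
\[
A+B\ge-\frac{\chi r}4\,(w-2w^2e^{-s}).
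\]
If $s\le\frac12$, then $w\ge0.95$ and $2we^{-s}>1$. Thus $V_\kappa>0$ pointwise and \eqref{eq:goal} is clear. In particular, $V_0>0$.

Let now $s\ge\frac12$. Since $A$ is constant, $\ol{\psi_1^2}=\Var\psi$. By \eqref{eq:num} we have $\ol{\Lambda^2}\le0.015r^2$, so $\ol{B^2}/\ol A\le0.03\chi re^s$. The quotient $\mu/y$ decreases in $y$, and $y\le1.61$. Hence $\mu\ge0.233y\ge0.93\,rs/\pi^2$. As $\chi\le4/\pi^2$, inequality \eqref{eq:crit} follows from
\[
0.12e^s+\max_{0\le w\le1}(w-2w^2e^{-s})\le0.93s .
\]
On $[\frac12,2]$ the maximum is at most $e^s/8$. On $[2,2.41]$ it equals $1-2e^{-s}\le0.83$. Both resulting upper bounds are convex in $s$, so it suffices to check the endpoints. The values of $0.245e^s$ at $s=\frac12$ and $s=2$ are below $0.41$ and $1.82$. Those of $0.12e^s+0.83$ at $s=2$ and $s=2.41$ are below $1.72$ and $2.17$. All four are less than $0.93s$.
\end{proof}

\section{Proofs for the reduced energy $F$}

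Let $L$ be given by \eqref{eq:opt} and multiply all lengths by $\sigma=\pi/d_*=\frac2\pi\ol a$. We keep the names $\ell$, $\Omega$ and $u$ for the rescaled objects. The thickness becomes $L$, the family $\St_{d_*}$ becomes $\St_\pi$, and
\begin{equation}\label{eq:scaled}
\sigma F[u]=\frac\sigma{\ell^2}\int_\Omega|\nabla u|+S[u]+\int_0^L\av{1-u_z^2}\dd z .
\end{equation}

\subsection{Proof of Theorem \ref{th:F}}

\emph{Step 1: Lower bound.} By \eqref{eq:range}, Proposition \ref{pr:key} applies. Consider
\begin{align*}
I_1&=\frac\sigma{\ell^2}\Big(\int_\Omega|\nabla u|-\int_\Omega|\nabla'u|\Big),&
I_2&=\int_0^L(1-G_0)\av{1-u_z^2}\dd z,\\
I_3&=\int_0^L\!\!\int_0^\pi g(z,t)\,W(u_z,t)\dd t\dd z,&
I_4&=\sum_k\Big(K_{|k|}(\hat u_k)-\int_0^LG_{|k|}|\hat u_k|^2\dd z\Big).
\end{align*}
All four terms are nonnegative by Lemma \ref{le:wave} and Proposition \ref{pr:key}. Slicing gives $\ell^{-2}\int_\Omega|\nabla'u|=\int_0^L\av{|\nabla u_z|}\dd z$. Since the first moment of $g$ equals $\sigma$ at every height,
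\[
I_3=\sum_k\int_0^LG_{|k|}|\hat u_k|^2\dd z-\int_0^LG_0\av{u_z^2}\dd z+\frac\sigma{\ell^2}\int_\Omega|\nabla'u| .
\]
The sums converge absolutely because $|G_\kappa|\le G_0<1$. Adding the four terms, we obtain
\begin{equation}\label{eq:id}
\sigma F[u]=\int_0^LG_0\dd z+I_1+I_2+I_3+I_4 .
\end{equation}
For $u=\sgn\cos x_1$ on $\T^2_{2\pi}$, all $I_i$ vanish by Lemma \ref{le:wave}, \eqref{eq:split} and Proposition \ref{pr:key}(ii). The constant $\int_0^LG_0$ does not depend on $\ell$, so it equals $\sigma f_*(T)$. This proves $F\ge f_*(T)$.

\medskip\noindent\emph{Step 2: Patterns of nearly minimal energy.} Let $F[u^j]\to f_*(T)$, so that all $I_i\to0$. Let $v^j$ be the average of $u^j$ over the thickness. Then $\av{|\nabla v^j|}$ is bounded. From $I_1\to0$, the energy bound and $(\int|\nabla u|)^2\ge(\int|\nabla'u|)^2+(\int|\partial_3u|)^2$ we get
\[
\operatorname*{ess\,sup}_z\ \av{|u^j_z-v^j|}\le\frac1{\ell_j^2}\int_\Omega|\partial_3u^j|\to0 .
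\]
Hence $I_2\to0$ gives $\av{1-(v^j)^2}\to0$. The map $v\mapsto\Gamma_tv$ is Lipschitz in $L^1$, uniformly in $t$. So $I_3\to0$ and Lemma \ref{le:wave} give $\int_0^\pi\ol g(t)\av{\Gamma_tv^j}\dd t\to0$, where $\ol g>0$ is the average of $g$ in $z$.

The term $I_4$ is a nonnegative quadratic form in $u$, bounded by $2\int_0^L\av{u_z^2}\dd z$. It therefore also tends to zero when evaluated at $v^j$. By \eqref{eq:split} and Proposition \ref{pr:key}(ii),
\[
\av{(\mathcal Mv^j)^2}\le C\sum_k\frac{\cos^2(\pi|k|/2)}{1+|k|^2}|\hat v^j_k|^2\to0 .
\]
Altogether, the nonnegative function
\[
q[v]=1-v^2+\int_0^\pi\ol g(t)\,\Gamma_tv\dd t+(\mathcal Mv)^2
\]
satisfies $\av{q[v^j]}\to0$.

Suppose that (ii) fails. Then there are $R,\delta>0$ such that, along a subsequence, $v^j$ has distance at least $\delta$ from $\St_\pi$ in $L^1(B_R(y))$ for a fraction at least $\delta$ of all points $y$ of the torus. By Fubini's theorem and Markov's inequality, we can choose such points $y_j$ with
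\[
\int_{\R^2}e^{-|x-y_j|}q[v^j]\dd x\to0,\qquad\sup_j\int_{\R^2}e^{-|x-y_j|}|\nabla v^j|<\infty .
\]
By compactness in $BV$, a subsequence of $v^j(\cdot+y_j)$ converges in $L^1_{\rm loc}(\R^2)$ to some $v\notin\St_\pi$. The map $q$ is continuous in $L^1_{\rm loc}$ on functions bounded by one, so $q[v]=0$. This contradicts Lemma \ref{le:rigid} and proves (ii).

\medskip\noindent\emph{Step 3: Equality.} If $F[u]=f_*(T)$, apply (ii) to the constant sequence. Then $u$ agrees with a stripe pattern over every disc, and hence is a stripe pattern. The converse holds by the definition of $f_*$. \qed

\subsection{Proof of Theorem \ref{th:thick}}

We let the walls undulate near one surface, in the spirit of \cite{Go}. By \eqref{eq:opt}, $\sigma^2=\frac2{\pi T}\int_0^La$, and $\int_0^\infty a=\frac74\zeta(3)<2.104$. For $T\ge1000$ this gives $\sigma\le0.0366$. Also $L\ge36$, since $L=36$ corresponds to $T<1000$. The rescaled period is a multiple of $8\pi$, so the pattern
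\[
u^\eps=\sgn\cos\big(x_1-\eps\,\eta(x_3)\cos\tfrac54x_2\big),\qquad\eta(z)=e^{-z/6},
\]
is admissible. Compared with $\eps=0$, the first term in \eqref{eq:scaled} grows by at most $\frac{\sigma\eps^2}{2\pi}\int_0^L(\eta'^2+\frac{25}{16}\eta^2)$.

Expand $u^\eps$ in a Fourier series in $x_1$. The harmonics $\pm n$ carry the total weight $8/(\pi n)^2$ and the modulation $\phi_n=\exp(\mp in\eps\eta\cos\frac54x_2)$. For $n=1$, Taylor expansion shows that their contribution to \eqref{eq:S}, divided by the weight, changes by
\[
\frac{\eps^2}2\Big(K_{\kappa_1}(\eta)-\int_0^LP_1\eta^2\Big)+O(\eps^4),\qquad\kappa_1=\frac{\sqrt{41}}4 .
\]
For $n\ge3$, all horizontal frequencies have modulus at least $n$, so we may bound $K_{|k|}$ by $K_n$. We then use \eqref{eq:split}, $|\phi_n|=1$ and the estimate $N_n(\psi)\le n^{-2}\int|\psi'|^2$. The corresponding change is at most $\frac{\eps^2}2\int\eta'^2$. Hence $\sigma(F[u^\eps]-f_*(T))$ is at most
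\[
\frac{4\eps^2}{\pi^2}\Big[\frac{\pi\sigma}8\int_0^L\!\big(\eta'^2+\tfrac{25}{16}\eta^2\big)+K_{\kappa_1}(\eta)-\int_0^L\!P_1\eta^2+\Big(\frac{\pi^2}8-1\Big)\int_0^L\!\eta'^2\Big]+O(\eps^4).
\]
We have $\int\eta^2\le3$, $\int\eta'^2\le\frac1{12}$ and $\int P_1\eta^2\ge\frac38(1-e^{-48})$. On the half-line, $K_\kappa(\eta)=1/(2\kappa+\frac13)$. The triangle inequality for $K_\kappa^{1/2}$ therefore gives $K_{\kappa_1}(\eta)\le(1+e^{-6})^2/(2\kappa_1+\frac13)$ on $(0,L)$. The bracket is at most
\[
0.0686+0.2844-0.3749+0.0195<0,
\]
and the claim follows for small $\eps>0$. \qed

\section{Proofs for the full energy $E$}

\begin{lem}[Reduction of the energy]\label{le:red}
For all $T,\ell>0$, $Q>1$ and $m\in H^1(\Omega;\Sp^2)$ we have $E[m]\ge(1-Q^{-1/2})F[m_3]$.
\end{lem}

\begin{proof}
Let $\delta=Q^{-1/2}$. The constraint $|m|=1$ implies $|\nabla m_3|\le|m'||\nabla m|$, so
\[
(1-\delta)|\nabla m_3|\le\frac1{4Q}|\nabla m|^2+(1-\delta)^2Q|m'|^2 .
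\]
Since $h$ is a linear contraction in $L^2$, Young's inequality gives
\[
\|h[m]\|_2^2\ge(1-\delta)\|h[m_3e_3]\|_2^2-(\delta^{-1}-1)\|m'\|_2^2 .
\]
After both bounds are inserted into $E$, the remaining coefficient of $|m'|^2=1-m_3^2$ is $Q-(1-\delta)^2Q-\delta^{-1}+1=\delta^{-1}\ge1-\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{th:E}}

The lower bound in (i), and part (ii), follow from Lemma \ref{le:red} and Theorem \ref{th:F}.

For the upper bound, let $u\in\St_d$ be $\ell$-periodic with normal $\nu$. Let $s$ be the signed distance to its walls, positive where $u=1$. We insert Bloch walls by setting
\[
m_3=\tanh(2Qs),\qquad m'=\frac{\nu^\perp}{\cosh(2Qs)} .
\]
The local energy density is $2Q/\cosh^2(2Qs)$, which contributes at most $2T/d$ to $E[m]$. The field $(m',0)$ is divergence free and creates no stray field. Moreover,
\[
\ell^{-2}\|m_3-u\|_2^2\le\ell^{-2}\int_\Omega(1-m_3^2)\dd x\le\frac T{dQ}.
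\]
With $\Sigma=\ell^{-2}\|h[ue_3]\|_2^2=f(T,d)-2T/d$, we conclude that
\[
E[m]\le\frac{2T}d+\Big(\sqrt\Sigma+\sqrt{\frac T{dQ}}\,\Big)^2\le(1+Q^{-1/2})f(T,d).
\]
As $\ell\to\infty$, compatible widths can be chosen to converge to $d_*$. \qed

\appendix
\section{Proof of Lemma \ref{le:elem}}

\emph{Step 1: Bounds for $b$.} The inequalities $0<3(z\cosh z-\sinh z)\le z\sinh^2z$ follow by differentiation, so $0<b\le z/3$. We compute
\[
b'=\beta-2b\coth z,\qquad b''=b+\frac{6b}{\sinh^2z}-\frac2{\sinh z}.
\]
At a maximum point of $b$ we thus have $b=z/(2\cosh z)\le\frac13$. With $\tau=\tanh z$, the inequality $-b''\le\frac75b$ is equivalent to
\[
\operatorname{artanh}\tau\ge\tau+\frac{\tau^3/3}{1-3\tau^2/5}.
\]
This holds coefficient by coefficient, since $\frac1{2j+1}\ge\frac13(\frac35)^{j-1}$ for $j\ge1$.

\medskip\noindent\emph{Step 2: Lower bound for $\Lambda$.} With $p=a-b$, we must show that $\wt p\le\ol a$. Step 1 gives $b''\ge-\frac7{15}z$, and $b'(0)=\frac13$, so $b\ge\frac z3-\frac{z^3}{12}$. Also $\log\frac2z\le\log\coth\frac z2\le\log\frac2z+\frac{z^2}{12}$. Hence
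\[
p\le p_1:=z\log\frac2z-\frac z3+\frac{z^3}6 .
\]
The function $p_1$ is concave on $(0,1]$ and convex on $[1,\infty)$. For $L\le1$ we obtain
\[
\wt p\le p_1\Big(\frac L2\Big)=\frac L2\Big(\log\frac4L-\frac13+\frac{L^2}{24}\Big)\le\frac L2\Big(\log\frac2L+\frac12\Big)\le\ol a .
\]

Next, $p_1(\frac23)<0.56$, $|p_1'(\frac23)|<0.013$ and $p_1(1.21)<0.51$. Thus $p\le0.6$ on $(0,1.21]$. The expansion $p=2\sum_n\big(1-(n-\frac1n)z\big)e^{-nz}$ shows that $p\le2e^{-z}$ for $z\ge\frac38$. Since $\log\frac{10}3<1.21$, we have $p\le\min\{0.6,2e^{-z}\}$ everywhere. Consequently $\wt p\le0.6$ for all $L$. For $L\ge2.5$, convexity of the exponential gives $\wt p\le0.3+\frac{10}3e^{-L}$.

By \eqref{eq:a}, $L\ol a\ge2.1035-2.04(1+L)e^{-L}$ for $L\ge1$. It therefore suffices to check that
\begin{align*}
0.6L+2.04(1+L)e^{-L}&\le2.1035\quad\text{on }[1,2.5],\\
0.3L+(2.04+5.38L)e^{-L}&\le2.1035\quad\text{on }[2.5,6.3].
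\end{align*}
Both left sides are convex on their intervals. The endpoint values are below $2.102$ and $2.09$ in the first line, and below $2.03$ and $1.96$ in the second.

\medskip\noindent\emph{Step 3: Upper bounds for $\Lambda$.} Since $a(z)/z$ decreases, $\wt a\ge a(L)/2$. An integration by parts then gives
\[
\Lambda\le\ol a-\frac{a(L)}2=\frac1{2L}\int_0^Lz\beta\dd z .
\]
As $\beta$ decreases, the right side is at most $\rho_0(L)/4$ by Chebyshev's integral inequality. Furthermore,
\[
\frac b{z\beta}=\frac{z\coth z-1}{z^2}=\sum_{j\ge1}\frac2{z^2+\pi^2j^2}
\]
is decreasing. Hence $\frac12\int_0^Lz\beta\big/\int_0^Lb$ increases with $L$ to its limit $\frac74\zeta(3)<2.104$.

\medskip\noindent\emph{Step 4: Bounds for $\ol{\Lambda^2}=\Var\wt a$.} We have $za''=\beta\,(z\coth z-2)$. This lies in $[-1,1]$, because $1\le z\coth z\le1+z$ and $z(z-1)\le\sinh z$. Therefore $|\wt a'(z)|\le\frac12\log\frac{L-z}z$ on $(0,L/2)$. The right side is the derivative of $\frac L2\mathcal H(z/L)$, where $\mathcal H(s)=-s\log s-(1-s)\log(1-s)$. A variance is half the mean squared difference of two values, so
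\[
\ol{\Lambda^2}\le\frac{L^2}4\Big(\int_0^1\mathcal H^2-\Big(\int_0^1\mathcal H\Big)^2\Big)=\frac{L^2}4\Big(\frac7{12}-\frac{\pi^2}{18}\Big)\le\frac{L^2}{114}.
\]

For every affine function $\lambda$, the function $\Lambda$ is the orthogonal projection of $\lambda-a$ onto the symmetric functions of mean zero in $L^2(0,L)$. Thus $\int_0^L\Lambda^2\le\int_0^{6.3}(a-\lambda)^2$. Integrating the series \eqref{eq:a} term by term gives
\begin{gather*}
\int_0^\infty a^2=\sum_{j\ge1}\frac1{j^4}\Big(1+\frac13+\dots+\frac1{2j-1}\Big)<1.1157,\\
\int_0^{6.3}a>2.0767,\qquad\int_0^{6.3}(3.15-z)\,a\dd z>2.682 .
\end{gather*}
For the best affine approximation $\lambda$ on $(0,6.3)$ we obtain
\[
\int_0^L\Lambda^2\le1.1157-\frac{2.0767^2}{6.3}-\frac{12\cdot2.682^2}{6.3^3}<0.086 .
\]
This completes the proof. \qed

\end{document}
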